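# Poincaré's Problem for Reducible Differential Equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that algebraic integrability is decidable, in every dimension, for foliations solvable by quadratures and linear differential equations, for completely integrable Hamiltonian systems, and for triangular systems. No bound on the degree or genus of the leaves is assumed. In codimension two, hence for second order differential equations, the same algorithm stops on every foliation except possibly those whose Galois algebra consists of all vector fields or of all divergence-free vector fields.

## 1. Introduction

Poincaré [Po] asked how one can recognize that all solutions of an algebraic differential equation are algebraic. Painlevé [Pa] proposed two stages: reduce the equation to quadratures, then examine the periods of the integrals obtained. For plane foliations without rational first integral, Cousin, Lins Neto and Pereira [CLP] made the search for quadratures effective. Combot [Co] studied the second stage. Huang, Liu and Zhang [HLZ] have now carried out both, solving the problem on surfaces over $\overline{\mathbb Q}$.

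In codimension at least two, and so already for equations of second order, the problem is open. To our knowledge, it has been solved only for equations of special shape, such as abelian integrals [Ri], linear equations [BD, Si] and separated variables [Gr].

Here even the second stage presents a new difficulty. A foliation with algebraic leaves can carry highly transcendental transverse structures, because any connection or foliation on its space of leaves can be pulled back. Having reduced an equation to linear equations, one must still decide whether these come from the base of a fibration of unknown degree. This paper carries out that stage.

### 1.1. Equations solvable by classical methods

A foliation of codimension $q$ is *algebraically integrable* if it has $q$ algebraically independent rational first integrals.

**Theorem A.** *For each $n$ there is an algorithm whose input is a foliation on a variety of dimension at most $n$, defined over a finitely generated field of characteristic zero. Whenever it stops, it decides correctly whether the foliation is algebraically integrable. It stops on all algebraically integrable foliations, and on all of the following.*

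1. *Foliations of codimension $q$ with $q$ independent first integrals whose partial derivatives generate a field of finite transcendence degree. This includes Liouvillian first integrals and first integrals in towers of Picard–Vessiot extensions.*
2. *Rational Hamiltonian vector fields with $m$ degrees of freedom and $m$ independent rational first integrals in involution.*
3. *Systems $y_j'=F_j(x,y_1,\dots,y_j)$, $j=1,\dots,s$, with $F_j$ rational, in which each $y_j$ is either a scalar or a vector on which $F_j$ depends affinely.*

In case (2), the algorithm decides whether the system is maximally superintegrable by rational integrals.

### 1.2. Equations of second order

A foliation of codimension $q$ without nonconstant rational first integrals has a *Galois algebra*. This is a transitive Lie algebra of formal vector fields in $q$ variables, the transverse Lie algebra of Malgrange's groupoid [Ma]. We recall its construction in Section 6.

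**Theorem B.** *The algorithm stops on every foliation of codimension two, except possibly on those without nonconstant rational first integrals whose Galois algebra is, in suitable formal coordinates, the algebra of all vector fields or of all divergence-free vector fields.*

The exceptions are irreducible equations, such as the first Painlevé equation [Cas]. The theorem covers, for instance, homogeneous vector fields on $\mathbb C^3$, planar vector fields depending on a parameter, and all second order equations preserving a transverse web.

### 1.3. Abelian first integrals of bounded complexity

By an *abelian first integral* of a foliation we mean a nonzero closed $1$-form with algebraic coefficients which vanishes on the leaves. Its *complexity*, defined in Section 2, measures the number of its determinations and the size of its poles. Both theorems rest on the following bounds.

**Theorem C.** *Let $X$ be a smooth projective variety. In each of the situations below one can compute an integer $N$ with the stated property.*

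1. *Let $\nabla$ be a flat rational connection on a trivial bundle over $X$, with poles on a simple normal crossing divisor and with infinite differential Galois group. Every algebraically integrable foliation along which $\nabla$ has a rational basis of horizontal sections has an abelian first integral of complexity at most $N$.*
2. *Let $\mathcal G$ be a foliation of codimension one on $X$. Every algebraically integrable foliation of codimension at most two contained in $\mathcal G$ has an abelian first integral of complexity at most $N$.*

In both cases $N$ is independent of the algebraically integrable foliation.

### 1.4. Scope and earlier ideas

We do not solve the general problem in higher codimension: on an irreducible equation the algorithm may run forever. Moreover, it contains finitely many built-in integers, depending only on $n$, whose existence is proved in [HMX] and [SS] without explicit values. "Computable" is always meant relative to these constants.

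The case of Theorem C(2) where $\mathcal G$ has algebraic leaves is the bound of [HLZ]. Proposition 2.2 extends the period tests of [Ri, HLZ]. That infinite linear monodromy produces symmetric differentials is the theme of [BKT]. The characteristic polynomial of the $p$-curvature is used as in [EG], and the orbifold of §3.3 is Campana's orbifold base [Cam]. The frame bundle arguments of Section 6 go back to Cartan, Malgrange and Casale.

## 2. Abelian first integrals

This section fixes the conventions and explains how a single abelian first integral can be exploited.

### 2.1. Conventions

Varieties are complex and irreducible, and foliations may be singular. An algebraically integrable foliation $\mathcal F$ on $X$ is defined by a dominant rational map $f:X\dashrightarrow B$ with irreducible general fiber, where $\mathbb C(B)$ is its field of first integrals. We take $B$ smooth and projective. Generically finite covers affect neither algebraic integrability nor the existence of a nonconstant rational first integral.

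The data are defined over the algebraic closure $k\subset\mathbb C$ of an explicitly given finitely generated field, which may be enlarged at any time. Over such a field one can resolve singularities, compute global sections, eliminate quantifiers and find $\mathbb Q$-linear relations.

A *generic* linear section has coefficients algebraically independent over $k$. Any two are conjugate over $k$. Hence a bound computed from one of them is valid for a section chosen very general with respect to objects we do not know.

We use three known algorithms.

**(T1)** The Galois group of a linear differential equation over $k(t)$ is computable [Hr, Fe].

**(T2)** One can decide whether a divisor on a smooth projective variety has a principal nonzero multiple, and find it. For curves this is Risch's method of reduction in two different characteristics [Ri]. The general case follows because the torsion of the Picard group injects into that of a curve section; see [HLZ, Lemma 5.1].

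**(T3)** For a curve $C$ with Jacobian $J$, the action of $\operatorname{End}(J)\otimes\mathbb Q$ on holomorphic $1$-forms is computable. Indeed, by [PTL] and Faltings' theorem on the Tate conjecture, the Picard number of $C\times C$ is computable. One then lists correspondences until they span its rational Néron–Severi group.

### 2.2. Complexity

Let $X$ be smooth and embedded in a projective space. An *algebraic $1$-form* is a $1$-form $\omega$ with coefficients in the algebraic closure of $\mathbb C(X)$. It has *complexity at most $N$* if

- it has at most $N$ conjugates, and
- for some nonzero $Q\in H^0(X,\mathcal O_X(N))$, the coefficients of $Q\omega$ in local frames of $\Omega^1_X(N)$ are integral over $\mathcal O_X$.

If $s_i$ is the $i$-th elementary symmetric function of the conjugates, the second condition says that $Q^is_i$ is regular for all $i$.

An effective divisor of degree $\delta$ is contained, with its multiplicities, in the zero divisor of a nonzero section of $\mathcal O_X(\delta)$. So to bound the complexity it suffices to bound the number of conjugates and the degree of the poles. In particular, a nonconstant first integral $u$ of bounded degree gives an abelian first integral $du$ of bounded complexity.

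**Lemma 2.1.** *Given $(X,\mathcal F)$ and $N$, one can decide whether $\mathcal F$ has an abelian first integral of complexity at most $N$, and find one if it exists.*

*Moreover, let $(X,\mathcal F)$ be defined over a finitely generated ring $R\subset\mathbb C$. If such a form, with separable coefficients, exists on the geometric fibers over a Zariski dense set of closed points of $\operatorname{Spec}R$, then one exists over $\mathbb C$.*

*Proof.* Consider the polynomials
$$
P=t^r+\sum_{i=1}^r\frac{\sigma_i}{Q^i}\,t^{r-i},\qquad 1\le r\le N,\quad \sigma_i\in H^0\big(X,\operatorname{Sym}^i\Omega^1_X(iN)\big),
$$
with $Q\ne0$ and $\sigma_r\neq0$. They depend on finitely many parameters. On a fixed chart with étale coordinates, where $\mathcal F$ is regular, impose these conditions:

- wherever $Q\neq0$, the polynomial is a product $\prod_j(t-\omega_j)$ with the $\omega_j$ covectors;
- at some such point the $\omega_j$ are distinct;
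- at every point where they are distinct, they annihilate $T\mathcal F$, and their Jacobian matrices, obtained by implicit differentiation, are symmetric.

The forms sought are exactly the roots of such polynomials. The conditions form a first order formula in the language of fields, the same in all characteristics. After shrinking $\operatorname{Spec}R$, the spaces of sections commute with base change. Both assertions now follow from quantifier elimination and Chevalley's theorem. ∎

### 2.3. The period test

**Proposition 2.2.** *Given $\mathcal F$ and an abelian first integral $\omega$, one can establish in finite time one of the following statements: $\mathcal F$ has a nonconstant rational first integral, or $\mathcal F$ is not algebraically integrable.*

*Proof.* Passing to a smooth projective model of a finite cover, assume that $\omega$ is rational.

If $\mathcal F$ is defined by $f:X\dashrightarrow B$, every closed rational $1$-form vanishing on $\mathcal F$ comes from $B$. Indeed, it can be written $\sum a_i\,db_i$ for a transcendence basis $(b_i)$ of $\mathbb C(B)$, and closedness forces the $a_i$ to be first integrals. Such a form is holomorphic on $X$ exactly when it is holomorphic on $B$.

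Compute the space $V$ of holomorphic $1$-forms vanishing on $\mathcal F$.

Suppose first that $V\neq0$. If $\mathcal F$ is algebraically integrable, then $V$ is the space of $1$-forms of a quotient of $\operatorname{Alb}(X)$, namely $\operatorname{Alb}(B)$. Conversely, if $V$ has this form, the map to the quotient is nonconstant and contracts the leaves, so there is a nonconstant first integral.

To test the property, let $J\to\operatorname{Alb}(X)$ be the surjection from the Jacobian of a smooth curve section. By complete reducibility, the property holds if and only if $V$ is spanned by the images of the maps $\varphi^*$, where $\varphi\in\operatorname{End}(J)\otimes\mathbb Q$ and $\operatorname{im}\varphi^*\subset V$. By (T3), this is a question of linear algebra.

Suppose now that $V=0$. If $\mathcal F$ is algebraically integrable, then $H^1(B,\mathbb C)=0$. Residue divisors on $B$ are then combinations of principal divisors, and closed forms without residues are exact. Hence
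$$
\omega=du_0+\sum_j\mu_j\frac{du_j}{u_j},\qquad u_0,u_j\in\mathbb C(B),\tag{2.1}
$$
with the $\mu_j$ linearly independent over $\mathbb Q$.

If $\omega$ has no residues, (2.1) forces $\omega=du_0$. Exactness is decidable, since the poles of a primitive are bounded by those of $\omega$, and a primitive is a first integral.

Otherwise write $\operatorname{Res}\omega=\sum\lambda_iD_i$, with nonzero integral divisors $D_i$ and with the $\lambda_i$ linearly independent over $\mathbb Q$. By (2.1), $D_1$ must be a rational combination of the $\operatorname{div}(u_j)$. So a multiple of $D_1$ must be the divisor of a first integral. Algorithm (T2) either finds this first integral or shows that there is none. ∎

## 3. Flat connections

We prove Theorem C(1). Write $\nabla=d+A$, let $r$ be its rank and $Z$ the polar divisor of $A$, with multiplicities, and put $U=X\setminus Z$. Let $\mathcal F$ be an algebraically integrable foliation along which $\nabla$ has a rational horizontal basis.

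Restrict $\nabla$ to a generic curve section, push it forward to $\mathbb P^1$, and compute the Galois group by (T1). Let $\iota$ be its number of connected components.

Regularity of singularities is detected on the curve, and the fundamental group of its intersection with $U$ surjects onto $\pi_1(U)$. In the regular case, the Galois group $G$ of $\nabla$ is the Zariski closure of the monodromy $\rho$. It is then a quotient of a finite index subgroup of the computed group, so $[G:G^0]\le\iota$. In all cases, $G$ is infinite if and only if the computed group is infinite. Thus this hypothesis can be checked.

### 3.1. Irregular singularities

**Lemma 3.1.** *If $\nabla$ is irregular, then $\mathcal F$ has an abelian first integral of complexity at most $\max(r,\deg Z)$.*

*Proof.* Spread all the data out over a finitely generated ring $R$, including the first integrals of $\mathcal F$ and the horizontal basis. For a closed point $s$ of residue characteristic $p$, let
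$$
\psi_s(v)=\nabla_v^{\,p}-\nabla_{v^p}
$$
be the $p$-curvature. The endomorphisms $\psi_s(v)$ commute. Their joint eigenvalues are algebraic $1$-forms on the Frobenius twist $X_s'$, whose graphs make up the $p$-support. We use two theorems.

- If $\psi_s$ is nilpotent for all $s$ in a dense open set, then $\nabla$ has regular singularities [Ka, Theorem 13.0].
- For all $s$ in a dense open set, the $p$-support is Lagrangian [Bi].

Hence, for a Zariski dense set of points $s$, there is a nonzero eigenform $\omega_s$, and it is closed. We may assume $p>r$, so that $\omega_s$ is separable. It has at most $r$ conjugates.

If $v$ is tangent to $\mathcal F$, so is $v^p$, as it annihilates the same first integrals. Evaluating on the horizontal basis gives $\psi_s(v)=0$. So $\omega_s$ vanishes on the twist of $\mathcal F$.

Finally, for a coordinate vector field $\partial$, the matrix of $(\partial+A(\partial))^p$ has poles bounded by $pZ$. This divisor is the pull-back of the twist $Z'$ by the relative Frobenius. Thus the poles of $\omega_s$ are bounded by $Z'$.

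Frobenius is an automorphism of the algebraic closure of the residue field, so we may undo the twist. Lemma 2.1 concludes the proof. ∎

### 3.2. Monodromy with an abelian quotient

Assume from now on that $\nabla$ is regular. Let $U'\to U$ be the étale cover defined by $\rho^{-1}(G^0)$. Its degree is at most $\iota$. By hypothesis, $\rho$ is trivial on a dense Zariski open subset of a general leaf.

**Lemma 3.2.** *If $G^0$ is not perfect, then $\mathcal F$ has an abelian first integral of complexity at most $\max(\iota,\deg Z)$.*

*Proof.* The group $G^0$ surjects onto $\mathbb C$ or $\mathbb C^*$. Let $F\subset U'$ be a sufficiently small Zariski open subset of a general leaf. We obtain an infinite quotient of $H_1(U',\mathbb Z)$ which kills $H_1(F,\mathbb Z)$. Therefore
$$
K=\ker\big(H^1(U',\mathbb Q)\to H^1(F,\mathbb Q)\big)
$$
is nonzero. It does not depend on the general leaf.

The space $K$ is a mixed Hodge substructure with types among $(1,0)$, $(0,1)$ and $(1,1)$. So $K\otimes\mathbb C$ contains the class of a nonzero logarithmic $1$-form $\omega$ on $U'$. Logarithmic forms are closed and inject into cohomology [De]. Hence $\omega$ vanishes on $F$.

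The elementary symmetric functions of its conjugates are sections of $\operatorname{Sym}^i\Omega^1_X(\log Z)$, which gives the bound. ∎

### 3.3. Monodromy with a semisimple quotient

A representation of $\pi_1(Y)$ is *big* if it has infinite image on the normalization of every positive dimensional subvariety through a very general point. We need the following two results.

**Theorem 3.3** ([CDY, Corollary B]). *Let $U'$ be smooth and quasi-projective, with a Zariski dense representation of $\pi_1(U')$ in a nontrivial connected semisimple group. After a finite étale cover and a proper birational modification of $U'$, the representation is the pull-back of a big representation under a dominant morphism $h$ to a positive dimensional variety $Y$ of log general type.*

**Theorem 3.4** ([HMX, Theorem 1.3]). *For each $d$ there are $m_d\in\mathbb N$ and $v_d>0$ with the following property. Let $(W,\Delta)$ be a projective log canonical pair of dimension $d$, with coefficients of the form $1-1/e$, $e\in\mathbb N\cup\{\infty\}$. If $K_W+\Delta$ is big, then its volume is at least $v_d$, and $|\lfloor m_d(K_W+\Delta)\rfloor|$ defines a birational map.*

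We have no control on the degree of the cover in Theorem 3.3. We remove it by descending to an orbifold.

**Lemma 3.5.** *If $G^0$ is perfect, then $\mathcal F$ has a nonconstant first integral which is the quotient of two generically proportional sections of $\Omega^d_X(\log Z)^{\otimes m_d}$, for some $1\le d\le\dim X$.*

*Proof.* Let $\bar\rho$ be the monodromy modulo the radical of $G^0$. Since $G^0$ is perfect and nontrivial, Theorem 3.3 applies to $\bar\rho$ on $U'$. We may enlarge the resulting étale cover to a Galois cover $\widehat U\to U$.

The representation $\bar\rho$ has finite image on the general fibers of $h$. By bigness, $h$ contracts every subvariety through a very general point on a dense open subset of which $\bar\rho$ has finite image.

This description of the foliation defined by $h$ is invariant under the deck group. That foliation therefore descends to $X$, where it is defined by a map $g:X\dashrightarrow W$ with irreducible general fiber and $d=\dim W=\dim Y$. The same description shows that $g$ contracts the leaves of $\mathcal F$.

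Choose a smooth projective model $W$ such that every prime divisor of $X$ dominates $W$ or a divisor of $W$. For a prime divisor $D\subset W$, let $e_D$ be the least multiplicity in $g^*D$ of a prime divisor of $U$, with $e_D=\infty$ if there is none. Put
$$
\Delta=\sum_D\Big(1-\frac1{e_D}\Big)D .
$$
After further blow-ups of $W$, the divisor defined by this rule has simple normal crossing support. So $(W,\Delta)$ is log canonical.

Let $\alpha$ be a rational section of $K_W^{\otimes m}$ with a pole of order $\nu$ along $D$. Let $E$ be a prime divisor, on some model of $X$, dominating $D$ with multiplicity $e$. The order of $g^*\alpha$ along $E$ is
$$
m(e-1)-e\nu\ \text{ in }(\Omega^d)^{\otimes m},\qquad e(m-\nu)\ \text{ in }\Omega^d(\log E)^{\otimes m}.
$$
Logarithmic forms remain logarithmic on all higher models. It follows that
$$
g^*\alpha\in H^0\big(X,\Omega^d_X(\log Z)^{\otimes m}\big)\iff\alpha\in H^0\big(W,\lfloor m(K_W+\Delta)\rfloor\big).\tag{3.1}
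$$

Now take a logarithmic pluricanonical form of $Y$ and pull it back to $\widehat U$. The elementary symmetric functions of its translates under the deck group are logarithmic on $(X,Z)$. They come from $W$, because $\mathbb C(Y)$ is algebraic over $\mathbb C(W)$ and $\mathbb C(W)$ is algebraically closed in $\mathbb C(X)$.

By (3.1), the log canonical ring of $Y$ is thus algebraic over that of $(W,\Delta)$. The former has transcendence degree $d+1$, so $K_W+\Delta$ is big. Theorem 3.4 and (3.1) provide the two sections. ∎

### 3.4. Synthesis

Compute $c$ such that each of the bundles $\Omega^d_X(\log Z)^{\otimes m_d}$ embeds in a direct sum of copies of $\mathcal O_X(c)$. The first integral of Lemma 3.5 is then a quotient of two sections of $\mathcal O_X(c)$, and its differential has complexity at most $2c$. Theorem C(1) holds with
$$
N=\max(r,\ \deg Z,\ \iota,\ 2c).\qquad∎
$$

## 4. Foliations of codimension one

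We prove Theorem C(2), using the classification of foliations on surfaces. We may assume $\dim X\ge2$. Let $\mathcal F\subset\mathcal G$ be defined by $f:X\dashrightarrow B$, with $\dim B\le2$. In this section, *bounded* means bounded by a number computable from $(X,\mathcal G)$.

### 4.1. Restriction to a surface

Restrict $\mathcal G$ to a generic linear section of dimension two and reduce its singularities. We obtain a smooth surface $S$ with a reduced foliation $\mathcal H$. Fix a very ample divisor $H$ on $S$ such that $H-\mathcal O_S(1)$ is nef.

By §2.1, we may regard the section as very general with respect to $f$. It therefore suffices to find a nonzero closed algebraic $1$-form on $B$, with boundedly many conjugates, whose pull-back to $S$ has poles of bounded degree.

The Camacho–Sad formula and the formula $N\mathcal H\cdot C=C^2+Z(\mathcal H,C)$ give a computable $\Gamma$ such that
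$$
|C^2|\le\Gamma,\qquad|N\mathcal H\cdot C|\le\Gamma\tag{4.1}
$$
for every reduced $\mathcal H$-invariant curve $C$. Indeed, the local indices at each singularity range over a known finite set; see [CLP, Lemma 6.1].

### 4.2. Algebraic leaves

Suppose $\mathcal G$ is defined by a map to a curve $B_1$ with irreducible general fiber. By Bertini's theorem, its restriction $g:S\to B_1$ has connected fibers.

By [HLZ, Proposition 3.4 and Lemma 4.1], which are proved over $\mathbb C$, there are explicit constants $M_0$ and $B_*$ for which one of the following holds:

- the fibers of $g$ have degree at most $M_0$;
- there is a nonzero rational $12$-differential $\eta$ on $B_1$ such that $g^*\eta$, as a section of $(N^*\mathcal H)^{\otimes12}$, has zeros and poles of total degree at most $B_*$.

The constants depend only on $H^2$, $K\mathcal H\cdot H$, $N\mathcal H\cdot H$ and the list of quotients of eigenvalues of $\mathcal H$.

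In the first case take a holomorphic $1$-form on $B_1$, or the differential of a coordinate if $B_1=\mathbb P^1$. In the second take $\eta^{1/12}$. These forms vanish on $\mathcal G$, hence on $\mathcal F$.

In the remaining cases $B$ is a surface and $\mathcal G=f^*\mathcal G_B$, where $\mathcal G_B$ has no rational first integral and may be assumed reduced. Write $g:S\dashrightarrow B$ for the restriction of $f$. By [McQ, Br], either $\mathcal G_B$ has Kodaira dimension $0$, $1$ or $2$, or it is a Hilbert modular foliation.

### 4.3. Positive Kodaira dimension

For $a,b\ge0$, pull-back gives an injection
$$
H^0(B,\,aK\mathcal G_B+bK_B)\hookrightarrow H^0(S,\,aK\mathcal H+bK_S);
$$
see [CLP, Lemma 5.1].

In Kodaira dimension one, the left side has dimension at least two for $b=0$ and some $a\le42$ [CLP, Theorem 4.14]. In Kodaira dimension two, there are universal $a,b>0$ for which it defines a birational map [SS, Theorem 1.4]. In both cases the quotient of two sections is a nonconstant function on $B$ of bounded degree on $S$.

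### 4.4. Kodaira dimension zero

Here $K\mathcal G_B^{\otimes m}$ has a nonzero section for some $m\le12$ [Pe]. On the associated cyclic cover, the foliation is birationally generated by a global vector field [McQ, Br]. It is therefore defined there by a closed rational $1$-form $\omega$; see the proof of [CLP, Proposition 2.4].

As there is no rational first integral, $\omega$ is unique up to a constant. So $\omega^{\otimes m}$ is rational on $B$.

Let $R\equiv-N\mathcal H$ be the $\mathbb Q$-divisor of $g^*\omega$. Write $R=R_++R_-$, where $R_-$ collects the coefficients $\le-1$. We argue as in [CLP, §6.3]. By [CLP, Theorem 3.14, Lemmas 6.3 and 6.4], the support of $R_+$

- lies in the zero set of a nonzero section of $K\mathcal H^{\otimes l}$ for some $l\le12$,
- is disjoint from the support of $R_-$, and
- has negative definite intersection matrix.

Thus it has bounded degree. Its components $C_j$ satisfy $R_+\cdot C_j=-N\mathcal H\cdot C_j$. By (4.1), this is an invertible linear system of bounded size with bounded integer entries, so the coefficients of $R_+$ are bounded.

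Consequently $-R_-\cdot H=N\mathcal H\cdot H+R_+\cdot H$ is bounded. So are the poles of $g^*\omega$.

### 4.5. Hilbert modular foliations

Now $B$ is a resolution $\pi:B\to Y$ of the Baily–Borel compactification of the quotient of the bidisc by an irreducible lattice, possibly cocompact. We may assume that the reduced exceptional divisor $D$ has simple normal crossings.

The leaves of $\mathcal G_B$ in the quotient are dense, so all its invariant algebraic curves lie in $D$. The cotangent bundles of the two factors give nef classes $P$ and $P'$, orthogonal to the components of $D$, with
$$
P^2=P'^2=0,\qquad P+P'=\pi^*K_Y .
$$
The difference $K\mathcal G_B-P$ is effective, and $N^*\mathcal G_B-P'$ is supported on $D$ [Br, Chapter 9]. Since $Y$ is log canonical and $K_Y$ is ample, $K_B+D$ is big. Its volume is $2P\cdot P'\ge v_2$.

Resolve the indeterminacies of $g$. Every invariant curve of the resulting surface is mapped to a point of $Y$. This includes the new exceptional curves, because $\mathcal H$ is reduced. Hence $g^*P$ descends to a nef class $L$ on $S$ with $L^2=0$, orthogonal to all invariant curves.

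The conormal bundle of the pulled back foliation differs from $g^*P'$ by curves contracted in $Y$, and $K\mathcal H-L$ is effective. Therefore
$$
|N\mathcal H\cdot L|=(\deg g)\,P\cdot P'\ge v_2/2,\qquad 0<L\cdot H\le K\mathcal H\cdot H.\tag{4.2}
$$

Let $C$ be the union of the finitely many $\mathcal H$-invariant curves. Write $C=\alpha L+C'$ with $C'\cdot H=0$. Then $C'^2=C^2$, which is bounded by (4.1). The intersection form is negative definite on $H^\perp$, so $N\mathcal H\cdot C'$ is bounded too. From
$$
\alpha\,N\mathcal H\cdot L=N\mathcal H\cdot C-N\mathcal H\cdot C'
$$
and (4.2), we see that $\alpha$ is bounded. Hence so is $C\cdot H=\alpha\,L\cdot H$.

Since $\mathcal G_B$ is reduced, every curve of $S$ mapped into $D$ is invariant. So $H^0(B,m_2(K_B+D))$ injects into $H^0(S,m_2(K_S+C))$. Theorem 3.4 now gives a nonconstant function on $B$ of bounded degree on $S$.

### 4.6. Synthesis

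We do not need to know which case occurs. The largest of the bounds in §§4.2–4.5 proves Theorem C(2). The bound of §4.2 is omitted if some quotient of eigenvalues of $\mathcal H$ is not a negative rational number, since that case is then impossible. ∎

## 5. The algorithm

### 5.1. Reductions

A *transverse tensor* of a foliation $\mathcal G$ is a germ of holomorphic section of
$$
\mathcal T=N\mathcal G^{\otimes a}\otimes N^*\mathcal G^{\otimes b}
$$
which is constant along the leaves for the Bott connection. For $a=b=0$ it is a local first integral.

Write the tensor in a rational frame, and let $M$ be the $\mathbb C(X)$-vector space spanned by its coefficients and all their partial derivatives. The tensor is *holonomic* if $M$ has finite dimension. In that case $M$ is a flat connection, and its Galois group is finite exactly when the tensor is algebraic.

A *reduction* of $\mathcal F$ is a generically finite cover on which $\mathcal F$ is contained in a foliation $\mathcal G$ of one of the following types.

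- **(a)** $\mathcal G$ has a holonomic transverse tensor which is not algebraic.
- **(b)** $\mathcal G$ is the pull-back of a foliation by curves on a surface, under a dominant rational map which does not contract the leaves of $\mathcal F$.
- **(c)** $\mathcal G$ has codimension one, and $\mathcal F$ has codimension at most two.

Reductions are given by finite algebraic data which can be verified. In case (a), the data are a flat connection $M$ with infinite Galois group and an element $\tau\in\mathcal T\otimes M$, horizontal along $\mathcal G$, whose coefficients generate $M$ as a differential module. Thus a search through all such data, over extensions of $k$, finds a reduction whenever one exists.

**Lemma 5.1.** *Given a reduction of $\mathcal F$, one can compute a smooth projective model of the cover and an integer $N$ with the following property: if $\mathcal F$ is algebraically integrable, it has an abelian first integral of complexity at most $N$ on that model.*

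*Proof.* We work on the cover and assume that $\mathcal F$ is defined by $f:X\dashrightarrow B$.

Case (c) is Theorem C(2).

In case (b), the images of the leaves of $\mathcal F$ are invariant algebraic curves covering the surface. So $\mathcal G$ is algebraically integrable, and Theorem C(2) applies to $\mathcal G$ itself.

In case (a), complete a transcendence basis $(b_i)$ of $\mathbb C(B)$ to a transcendence basis $(b_i,c_j)$ of $\mathbb C(X)$. The fields $\partial/\partial c_j$ span $T\mathcal F$. Since $\mathcal G$ contains $\mathcal F$, it comes from $B$, and $\mathcal T$ has a frame pulled back from $B$. In this frame the coefficients of $\tau$ lie in
$$
M_0=\{\mu\in M:\ \partial\mu/\partial c_j=0\ \text{ for all }j\}.
$$
The set $M_0$ is stable under the $\partial/\partial b_i$, so it spans a differential submodule, which must be all of $M$. Thus $M$ has a basis horizontal along $\mathcal F$. Blow up until the poles of $M$ have simple normal crossings, and apply Theorem C(1). ∎

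### 5.2. Description

If $\mathcal F$ has codimension zero, answer *yes*. Otherwise run two searches in parallel.

1. **Search for a nonconstant rational first integral $u$.** If one is found, replace $k$ by the algebraic closure of $k(u)$, and $X$ by a component of the geometric generic fiber of $u$. Then start again. This lowers the codimension by one and does not change the answer.

2. **Search for a reduction.** If one is found, compute $N$ by Lemma 5.1 and apply Lemma 2.1. If there is no abelian first integral of complexity at most $N$, answer *no*. If there is one, apply Proposition 2.2. This either gives the answer *no* or guarantees that the first search will succeed.

**Theorem 5.2.** *Every answer of the algorithm is correct. Let $V$ be the Zariski closure of a very general leaf. The algorithm stops if $\mathcal F$ is algebraically integrable, or if $\mathcal F|_V$ has a reduction.*

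*Proof.* Correctness follows from Lemma 5.1 and Proposition 2.2.

If the algorithm does not stop earlier, it reaches a foliation without nonconstant rational first integrals. This is the restriction of $\mathcal F$ to the geometric generic fiber of the map given by all its first integrals. By [Bo], the very general fibers of this map are the Zariski closures of very general leaves. So this foliation becomes $\mathcal F|_V$ under a suitable embedding of its base field in $\mathbb C$.

If it has codimension zero, the answer is *yes*. If it has a reduction, the second search finds one, and the only possible outcome is *no*. ∎

## 6. Existence of reductions

### 6.1. The Galois algebra

Let $\mathcal F$ have codimension $q\ge1$ and no nonconstant rational first integral. Over its regular locus, let $R_j$ be the bundle of $j$-jets of submersions $h:(X,x)\to(\mathbb C^q,0)$ which are constant on leaves. The foliation lifts to an algebraic foliation on $R_j$, whose leaves are the graphs of
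$$
y\longmapsto \text{the }j\text{-jet at }y\text{ of }\ h-h(y)
$$
over the leaves of $\mathcal F$.

The limit $R_\infty$ carries the canonical $1$-form $\theta$, with values in the Lie algebra $W_q$ of formal vector fields. It satisfies
$$
d\theta+\tfrac12[\theta,\theta]=0 .
$$
Its components are algebraic $1$-forms on the $R_j$. They vanish on the lifted foliation and are invariant under it.

Lift a Zariski dense leaf to $R_\infty$, and let $P_j\subset R_j$ be the Zariski closure of the lift. Every rational first integral on $P_j$ is constant. The coefficients of a minimal linear relation among the restricted components of $\theta$, normalized so that one of them is $1$, are first integrals. Hence all relations are generated by those with constant coefficients.

These constant relations cut out a closed subspace $\mathfrak g\subset W_q$. By the structure equation it is a subalgebra. It is transitive because $P_j$ dominates $X$. This is the *Galois algebra* of $\mathcal F$. We write $\mathfrak g_0$ for the subalgebra of fields vanishing at the origin. Note that $\dim\mathfrak g\le\sup_j\dim P_j$.

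**Lemma 6.1.** *If $\mathcal F$ has an abelian first integral, or if $\mathfrak g$ has finite dimension, then $\mathcal F$ has a reduction of type (a).*

*Proof.* A primitive of an abelian first integral is a holonomic first integral. It is not algebraic, since algebraic first integrals are constant.

Suppose $\dim\mathfrak g<\infty$. Pulling back $\theta$ by an algebraic multisection of some $P_j\to X$, we obtain a flat $\mathfrak g$-valued form $\vartheta$ on a finite cover. It induces a generic isomorphism $N\mathcal F\to\mathfrak g/\mathfrak g_0$.

Consider the local $\mathfrak g$-valued solutions of
$$
d\xi+[\vartheta,\xi]=0.\tag{6.1}
$$
Each class $\xi\bmod\mathfrak g_0$ is a holonomic transverse vector field. Indeed, if $\vartheta(w)\equiv\xi$ and $v$ is tangent to $\mathcal F$, then
$$
\vartheta([v,w])\equiv v(\xi)+[\vartheta(v),\xi]=0\pmod{\mathfrak g_0}.
$$

A solution with values in $\mathfrak g_0$ is zero. For if it vanishes everywhere to order at least $l\geq1$ at the origin, then (6.1) and transitivity show that it vanishes to order at least $l+1$. Hence $\xi$ can be expressed linearly, with algebraic coefficients, through $\xi\bmod\mathfrak g_0$ and its derivatives. So we have a reduction of type (a) unless all solutions of (6.1) are algebraic.

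Assume they are. The subspace $\{\xi:\xi(x)\in\mathfrak g_0\}$ of the solution space then depends algebraically on $x$ and is constant along leaves. It is therefore constant, hence zero by the preceding paragraph. Thus $\mathfrak g_0=0$, and $\vartheta$ vanishes on $\mathcal F$.

The solutions of (6.1) are now algebraic first integrals, so they are constant. It follows that $\mathfrak g$ is abelian and $\vartheta$ is closed. This brings us back to the first case. ∎

### 6.2. Proof of Theorem A

Let $V$ be the Zariski closure of a very general leaf, and assume that $\mathcal F|_V$ has positive codimension. It has no nonconstant rational first integral. By Theorem 5.2, it suffices to find a reduction of $\mathcal F|_V$.

In case (1), some of the given first integrals form a local submersion $h$ defining $\mathcal F|_V$. The Zariski closures of the graphs of its jets have bounded dimension. Lifting the leaf by $h$, we find that $\dim P_j$ is bounded, and Lemma 6.1 applies.

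In case (2), $V$ lies in a common level set of the $m$ integrals. The Hamiltonian vector fields of the integrals form a commuting frame on this level set, and the given field is a constant combination of them. The dual coframe is closed. So $m-1$ independent constant combinations of the coframe define the foliation on the level set. As $\dim V\ge2$, one of them is nonzero on $V$, and Lemma 6.1 applies.

In case (3), let $V_j$ be the closure of the projection of $V$ to the coordinates $(x,y_1,\dots,y_j)$. Take the least $j$ with $\dim V_j\ge2$. On $V$, the unknowns $y_1,\dots,y_{j-1}$ are algebraic functions of $x$.

If $y_j$ is a scalar, $V\dashrightarrow V_j$ gives a reduction of type (b). Otherwise $y_j$ satisfies an inhomogeneous linear system with coefficients algebraic in $x$. Its constants of integration are holonomic first integrals on $V$. As $\dim V_j\ge2$, one of them is nonconstant, hence not algebraic. This is a reduction of type (a). ∎

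### 6.3. Proof of Theorem B

If $\mathcal F$ has a nonconstant rational first integral, then $\mathcal F|_V$ has codimension zero or one. In the latter case it is its own reduction of type (c). So Theorem 5.2 applies.

Assume there is no such first integral, and let $\mathfrak g\subset W_2$ be the Galois algebra.

Suppose $\mathfrak g_0$ preserves a line in $\mathfrak g/\mathfrak g_0$. The preimage $\mathfrak h$ of this line is a subalgebra of codimension one. Hence $\theta\bmod\mathfrak h$ is an integrable $1$-form on $P_1$. Its pull-back by a multisection defines a foliation of codimension one containing $\mathcal F$, which is a reduction of type (c).

Otherwise the linear isotropy is irreducible. By the classification of Lie and Cartan [SiSt], $\mathfrak g$ is then finite dimensional, or is conjugate to one of three algebras: all vector fields, those of zero divergence, or those of constant divergence. Lemma 6.1 treats the finite dimensional case, and the next two are the exceptions in the statement.

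For the last algebra, let $\theta^1,\theta^2$ be the components of $\theta\bmod\mathfrak g_0$, and put $\Theta=\theta^1\wedge\theta^2$. The divergence is a character of $\mathfrak g$. For a suitable choice of sign, $\eta=\pm\operatorname{div}\theta$ is therefore closed and satisfies $d\Theta=\eta\wedge\Theta$. Pulling back $\exp(-\int\eta)\,\Theta$ by a multisection, we obtain a holonomic transverse area form $\Omega$.

If $\Omega$ were algebraic, $\Omega/\Theta$ would be an algebraic first integral on $P_1$, hence constant. This would give $\eta\wedge\Theta=d\Theta=0$. That is impossible, because $\eta,\theta^1,\theta^2$ correspond to independent linear forms on $\mathfrak g$. So $\Omega$ gives a reduction of type (a). ∎

## References

- **[BD]** F. Baldassarri, B. Dwork, *On second order linear differential equations with algebraic solutions*, Amer. J. Math. 101 (1979).
- **[Bi]** T. Bitoun, *On the $p$-supports of a holonomic $\mathcal D$-module*, Invent. Math. 215 (2019); arXiv:1012.4081.
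- **[BKT]** Y. Brunebarbe, B. Klingler, B. Totaro, *Symmetric differentials and the fundamental group*, Duke Math. J. 162 (2013).
- **[Bo]** P. Bonnet, *Minimal invariant varieties and first integrals for algebraic foliations*, Bull. Braz. Math. Soc. 37 (2006).
- **[Br]** M. Brunella, *Birational geometry of foliations*, IMPA Monographs 1, Springer, 2015; completed by *Subharmonic variation of the leafwise Poincaré metric*, Invent. Math. 152 (2003).
- **[Cam]** F. Campana, *Orbifolds, special varieties and classification theory*, Ann. Inst. Fourier 54 (2004).
- **[Cas]** G. Casale, *Le groupoïde de Galois de $P_1$ et son irréductibilité*, Comment. Math. Helv. 83 (2008).
- **[CDY]** B. Cadorel, Y. Deng, K. Yamanoi, *Hyperbolicity and fundamental groups of complex quasi-projective varieties*, arXiv:2212.12225.
- **[CLP]** G. Cousin, A. Lins Neto, J. V. Pereira, *Toward effective Liouvillian integration*, arXiv:1604.05276.
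- **[Co]** T. Combot, *Reduction of symbolic first integrals of planar vector fields*, arXiv:2111.10809.
- **[De]** P. Deligne, *Théorie de Hodge II*, Publ. Math. IHÉS 40 (1971).
- **[EG]** H. Esnault, M. Groechenig, *Rigid connections and $F$-isocrystals*, Acta Math. 225 (2020).
- **[Fe]** R. Feng, *Hrushovski's algorithm for computing the Galois group of a linear differential equation*, Adv. Appl. Math. 65 (2015).
- **[Gr]** P. Grabowski, *On algebraic integrability of vector fields with rational function coefficients that separate variables*, arXiv:2609.00974.
- **[HLZ]** B. Huang, K. Liu, L. Zhang, *The Poincaré problem for rational first integrals*, arXiv:2612.32200.
- **[HMX]** C. Hacon, J. McKernan, C. Xu, *ACC for log canonical thresholds*, Ann. of Math. 180 (2014).
- **[Hr]** E. Hrushovski, *Computing the Galois group of a linear differential equation*, Banach Center Publ. 58 (2002).
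- **[Ka]** N. Katz, *Nilpotent connections and the monodromy theorem*, Publ. Math. IHÉS 39 (1970).
- **[Ma]** B. Malgrange, *Le groupoïde de Galois d'un feuilletage*, Monogr. Enseign. Math. 38 (2001).
- **[McQ]** M. McQuillan, *Canonical models of foliations*, Pure Appl. Math. Q. 4 (2008).
- **[Pa]** P. Painlevé, *Leçons sur la théorie analytique des équations différentielles*, Hermann, 1897.
- **[Pe]** J. V. Pereira, *On the height of foliated surfaces with vanishing Kodaira dimension*, Publ. Mat. 49 (2005).
- **[Po]** H. Poincaré, *Sur l'intégration algébrique des équations différentielles du premier ordre et du premier degré*, Rend. Circ. Mat. Palermo 5 (1891).
- **[PTL]** B. Poonen, D. Testa, R. van Luijk, *Computing Néron–Severi groups and cycle class groups*, Compos. Math. 151 (2015).
- **[Ri]** R. Risch, *The solution of the problem of integration in finite terms*, Bull. Amer. Math. Soc. 76 (1970).
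- **[Si]** M. F. Singer, *Algebraic solutions of $n$th order linear differential equations*, Queen's Papers in Pure and Appl. Math. 54 (1980).
- **[SiSt]** I. M. Singer, S. Sternberg, *The infinite groups of Lie and Cartan I*, J. Analyse Math. 15 (1965).
- **[SS]** C. Spicer, R. Svaldi, *Effective generation for foliated surfaces: results and applications*, arXiv:2104.11540.
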